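\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\kZ}{\mathcal Z}
\newcommand{\kN}{\mathcal N}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Potts model with external magnetic field on random planar maps]{Potts model with external magnetic field on random planar maps: Scaling hypothesis and critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Widom's scaling hypothesis for the $q$-state Potts model in a magnetic field on random planar maps, for every real $q\in(1,4)$. Near the critical point, the singular part of the free energy is asymptotically a homogeneous function of the temperature and the field, and this function depends only on $q$. Writing $\sqrt q=2\cos\pi\theta$, we obtain the critical exponents $\alpha=-\frac{2\theta}{1-2\theta}$, $\beta=\frac12$, $\gamma=\frac1{1-2\theta}$ and $\delta=\frac{3-2\theta}{1-2\theta}$ predicted by the KPZ relation, each with an asymptotic equivalent. The proof does not use an exact solution in the presence of a field. It is a blow-up analysis of the equations given by the cluster decomposition.
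\end{abstract}

\maketitle

\section{Introduction}

The Potts model extends the Ising model to $q$ spin values, and its random-cluster representation makes sense for real $q$. On a random planar map it is a basic model of matter coupled to two-dimensional quantum gravity. For $q<4$ its critical exponents are predicted by the relation of Knizhnik, Polyakov and Zamolodchikov \cite{KPZ}; see \cite{BJ} for numerical tests. Behind these exponents lies a stronger prediction, the scaling hypothesis of Widom \cite{Widom}: near the critical point, the free energy should be described by a single homogeneous function of the temperature and the field.

Without a field, the model was studied through matrix integrals in \cite{Kazakov,Daul,EB,ZJ}. Bernardi and Bousquet-M\'elou obtained algebraic and differential equations for its generating series \cite{BBM1,BBM2}, and left open the determination of the exponents for general $q$. Borot, Bouttier and Guitter \cite{BBG} derived the functional equations on which we build, solved them with elliptic functions and located the critical point. Bousquet-M\'elou and Notarantonio \cite{BMN} analyzed the case $q=3$ on triangulations. The geometry at the self-dual point has been studied since the work of Sheffield \cite{Sheffield}, and its metric scaling limit is the subject of the recent preprint \cite{OpenAI}.

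Much less is known in a magnetic field. For $q=2$, Boulatov and Kazakov \cite{BK} found the exponents $(\alpha,\beta,\gamma,\delta)=(-1,\frac12,2,5)$, and Tokka \cite{Tokka} gave a rigorous derivation on tetravalent maps. Both works rest on an explicit algebraic parametrization. For general $q$, we know of no published proof of the scaling hypothesis on random maps, nor of the values of $\gamma$ and $\delta$. (For the exponents on the square lattice, see \cite{Pei}.)

In this paper we prove the scaling hypothesis and compute the four exponents for all $q\in(1,4)$.

\subsection*{Potts model on planar maps}

Fix $q\in(1,4)$ and define $\theta\in(0,\frac13)$ by $\sqrt q=2\cos\pi\theta$. Fix also a weight $w>0$ per vertex. For $\nu>1$ and $h\geq0$, put
$$q_1=1,\qquad q_0=q-1,\qquad w_1=we^{h},\qquad w_0=we^{-h/(q-1)}.$$
The partition function of size $n$ is
$$\kZ_n(\nu,h)=\sum_{\mathfrak m}\ \sum_{O\subset \mathrm E(\mathfrak m)}(\nu-1)^{|O|}\prod_{\mathfrak c}\Big(w_1^{|\mathfrak c|}+(q-1)w_0^{|\mathfrak c|}\Big).$$
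Here $\mathfrak m$ ranges over the rooted planar maps with $n$ edges, $\mathfrak c$ ranges over the \emph{clusters}, that is, the connected components of $(\mathrm V(\mathfrak m),O)$, and $|\mathfrak c|$ is a number of vertices. For integer $q$ this is the Potts model with weight $\nu$ per monochromatic edge, in which the field $h$ is coupled to the spin equal to $1$ on the first color and to $-\frac1{q-1}$ on the others.

The free energy and the magnetization are
$$F(\nu,h)=\lim_{n\to\infty}\frac1n\log\kZ_n(\nu,h),\qquad M(\nu,h)=\partial_h^+F(\nu,h).$$
Let $\varphi_\star$ be the unique solution in $(0,\pi)$ of the first equation below, and define $\nu_\star$ by the second:
\begin{equation}\label{eq:crit}
\frac{\int_0^{\pi-\varphi_\star}\sin s\,\sin\theta s\,ds}{\int_0^{\varphi_\star}\sin s\,\sin\theta s\,ds}=w\sqrt q,
\qquad
\nu_\star=1+\sqrt q\ \frac{\sin\theta(\pi-\varphi_\star)}{\sin\theta\varphi_\star}.
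\end{equation}
For $w=1/\sqrt q$ this is the self-dual point $\nu_\star=1+\sqrt q$. Finally, set
$$\alpha=-\frac{2\theta}{1-2\theta},\qquad\beta=\frac12,\qquad\gamma=\frac1{1-2\theta},\qquad\delta=\frac{3-2\theta}{1-2\theta}.$$

\begin{theo}\label{th:scaling}
There is a continuous function $\mathfrak F:\mathbb R\times[0,\infty)\to\mathbb R$, depending only on $q$ and satisfying
$$\mathfrak F(\lambda\tau,\lambda^{\beta\delta}h)=\lambda^{2-\alpha}\,\mathfrak F(\tau,h)\qquad\text{for all }\lambda>0,$$
with the following property. For every $w>0$ there are constants $c_1,c_2>0$ and a function $F_\reg$, analytic at $\nu_\star$, such that, as $(\nu,h)\to(\nu_\star,0)$ with $h\geq0$,
$$F(\nu,h)=F_\reg(\nu)+\mathfrak F\big(c_1(\nu-\nu_\star),c_2h\big)+o\big(|\nu-\nu_\star|^{2-\alpha}+h^{1+1/\delta}\big).$$
The function $\mathfrak F(\tau,\cdot)$ is convex. At each $h>0$ where it is differentiable, we have the equation of state
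$$\lim_{\lambda\to0}\lambda^{-\beta}M\big(\nu_\star+\lambda\tau/c_1,\ \lambda^{\beta\delta}h/c_2\big)=c_2\,\partial_h\mathfrak F(\tau,h).$$
\end{theo}

\subsection*{Critical exponents}

The spontaneous magnetization is $M_0(\nu)=M(\nu,0)$, and the susceptibility is $\chi(\nu)=\partial_h^+M(\nu,0)$. The next result shows in particular that $\mathfrak F$ does not vanish on the axes, except at the origin.

\begin{theo}\label{th:exp}
There are positive constants $c_\alpha,c_\beta,c_\delta,c_\gamma$, depending on $q$ and $w$, such that:
\begin{enumerate}
\item[(a)] $F(\nu,0)-F_\reg(\nu)\sim-c_\alpha|\nu-\nu_\star|^{2-\alpha}$ as $\nu\to\nu_\star$;
\item[(b)] $M_0(\nu)=0$ in a left neighborhood of $\nu_\star$, and $M_0(\nu)\sim c_\beta(\nu-\nu_\star)^{\beta}$ as $\nu\to\nu_\star^+$;
\item[(c)] $M(\nu_\star,h)\sim c_\delta\,h^{1/\delta}$ as $h\to0^+$;
\item[(d)] $\chi(\nu)\sim c_\gamma(\nu_\star-\nu)^{-\gamma}$ as $\nu\to\nu_\star^-$.
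\end{enumerate}
\end{theo}

For $q=2$ these are the exponents of \cite{BK,Tokka}, here on general maps instead of tetravalent ones. For $q=3$ they are $(\alpha,\beta,\gamma,\delta)=(-\frac12,\frac12,\frac32,4)$. We do not treat $q=4$, where logarithmic corrections are expected.

\subsection*{Organization of the paper}

Section \ref{sec:prel} encodes the model by three measures on the real line. In Section \ref{sec:zero} we describe the critical point, at which their supports touch. In Section \ref{sec:field} we zoom in on the point of contact. We show that only countably many limits can occur in each direction of the $(\nu,h)$-plane, and we deduce Theorem \ref{th:scaling} by a connectedness argument. Theorem \ref{th:exp} is proved last.

\section{Preliminaries}\label{sec:prel}

\subsection{Planar maps with weighted faces: generating series}\label{sec:boltz}

Fix $\ell>0$ and nonnegative weights $g=(g_j)_{j\geq1}$. Let $W_k(m)$ be the total weight of the rooted planar maps whose root face has degree $k$, with weight $m$ per vertex, $\ell$ per edge and $g_j$ per non-root face of degree $j$. We set $W_0(m)=m$. We use the following classical facts \cite{BDG,BG,BBG2}.

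Let $(R,S)$ be the smallest solution in $[0,\infty]^2$ of
\begin{equation}\label{eq:RS}
R=\ell m+\ell\sum_jg_j\,[u^{-1}]\Big(u+S+\frac Ru\Big)^{j-1},\qquad S=\ell\sum_jg_j\,[u^{0}]\Big(u+S+\frac Ru\Big)^{j-1}.
\end{equation}
Then $R$ and $S$ are power series in $m$ with nonnegative coefficients, and $\partial_mW_k=[u^0](u+S+R/u)^k$. Suppose that they are finite. Put $a(m)=S-2\sqrt R$ and $b(m)=S+2\sqrt R$, and let $\varsigma_m$ be the arcsine law on $[a,b]$. The $W_k(m)$ are the moments of the measure $\int_0^m\varsigma_{m'}\,dm'$, whose Stieltjes transform $G_m$ therefore satisfies
\begin{equation}\label{eq:dG}
\partial_mG_m(z)=\frac1{\sqrt{(z-a)(z-b)}}.
\end{equation}
Such square roots are always taken equivalent to $z$ at infinity. If the series $U'(z)=z/\ell-\sum_jg_jz^{j-1}$ has radius of convergence larger than $b$, then
\begin{equation}\label{eq:onecut}
U'(z)-2G_m(z)=P_m(z)\sqrt{(z-a)(z-b)},\qquad P_m(z)=\int\frac{U'(z)-U'(x)}{z-x}\,\varsigma_m(dx).
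\end{equation}
Moreover, \eqref{eq:RS} is equivalent to $\int U'\,d\varsigma_m=0$ and $\int xU'\,d\varsigma_m=2m$.

We record two consequences. First, $1/\ell-P_m(z)$ is a power series in $z$, $R$, $S$ and $g$ with nonnegative coefficients. Second, comparing \eqref{eq:dG} and \eqref{eq:onecut} near $a$ and $b$ gives, for $m$ below the radius of convergence of $R$ and $S$,
\begin{equation}\label{eq:speed}
\sqrt R\,P_m(b)\,b'(m)=1=-\sqrt R\,P_m(a)\,a'(m).
\end{equation}
Hence $P_m(b(m))$ is positive and nonincreasing in $m$, and $0<-a'(m)\leq b'(m)$.

\subsection{Planar maps with spins: cluster decomposition}

Give each cluster a color $i\in\{0,1\}$, with weight $q_iw_i^{|\mathfrak c|}$. Let $\kZ_n^1$ be the part of $\kZ_n$ in which the root cluster has color $1$. Then $\kZ_n^1\leq\kZ_n\leq q\kZ_n^1$, and gluing two maps at their root corners shows that $\kZ_n^1/w_1$ is supermultiplicative. So $F=-\log t_c$ exists, where $t_c=t_c(\nu,h)$ is the radius of convergence of $\sum\kZ_n^1t^n$. The function $F$ is convex in $h$, and Lipschitz in $(\log(\nu-1),h,\log w)$.

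From now on $\ell=\nu-1$. We give an extra weight $t$ to each vertex and each face, which amounts to $t^{n+2}$. The duals of the edges outside $O$ form the \emph{dual clusters}. Each face of degree $j$ of a cluster is filled with a ring of $j+k$ triangles, followed by a dual cluster with a boundary of length $k\geq0$. There are $\binom{j+k-1}k$ such rings, and the same holds with clusters and dual clusters exchanged \cite[Sections 2 and 3]{BBG}. Clusters and dual clusters are thus weighted as in Section \ref{sec:boltz}, with face weights
\begin{equation}\label{eq:ring}
g_j=\sum_k\binom{j+k-1}kW_k^*,\qquad g_j^*=\sum_k\binom{j+k-1}k\big(W_k^1+(q-1)W_k^0\big).
\end{equation}
Here $W^i_k=W_k(tw_i)$ is computed with the weights $(\ell,g)$, and $W_k^*=W_k(t)$ with the weights $(1,g^*)$. The generating series form the smallest solution of \eqref{eq:ring}, because iterating from zero counts the configurations of bounded nesting depth. Deleting the root loop shows that $W_1^1=\ell\sum_n\kZ_n^1t^{n+2}$.

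Let $\mu_i$ be the measure with moments $W_k^i$, and let $\mu_*$ be the image under $y\mapsto1-y$ of the measure with moments $W^*_k$. We call them the \emph{combinatorial measures}. Note that $g_j=\int y^{-j}\mu_*(dy)$.

A \emph{solution} with parameters $(\nu,h,t)$ is a triple of positive measures $\mu_0,\mu_1,\mu_*$ with the following properties. They have bounded densities and masses $tw_0,tw_1,t$. They are carried by intervals $I_i=[a_i,b_i]$ and $J=[c,d]$, with $b_i\leq c$. If $G_0,G_1,G_*$ are their Stieltjes transforms, the functions
\begin{equation}\label{eq:V}
V_i=\frac z\ell+G_*-2G_i,\qquad V_*=z-1+G_1+(q-1)G_0-2G_*
\end{equation}
satisfy $V_i=P_i\sqrt{(z-a_i)(z-b_i)}$ and $V_*=P_*\sqrt{(z-c)(z-d)}$, where
\begin{equation}\label{eq:P}
P_i(z)=\frac1\ell-\int\frac{\mu_*(dy)}{(y-z)\sqrt{(y-a_i)(y-b_i)}},\qquad
P_*(z)=1-\sum_iq_i\int\frac{\mu_i(dx)}{(z-x)\sqrt{(c-x)(d-x)}}.
\end{equation}
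The density of $\mu_i$ is then $\frac1{2\pi}P_i(x)\sqrt{(x-a_i)(b_i-x)}$, and $P_i$ is decreasing, with values in $[0,1/\ell]$, on $(-\infty,b_i]$. Symmetric statements hold for $\mu_*$. In particular, a limit of solutions is a solution. A solution is \emph{regular} if $P_1(b_1)$, $P_*(c)$ and $c-b_1$ are all positive, and \emph{critical} otherwise.

The next proof uses the convexity of a logarithmic energy, in the spirit of \cite{GJSZ}.

\begin{lemm}\label{le:unique}
For $t<t_c$, the combinatorial measures form a regular solution. Conversely, if a solution exists, then $t\leq t_c$ and the solution consists of the combinatorial measures.
\end{lemm}

\begin{proof}
For $t<t_c$, the series $S=\partial_mW_1^1$ is finite. By \eqref{eq:RS}, so are $R$ and all the $g_j$, and hence all the $W_k^*$. This also holds for a slightly larger $t$, so the dual series $R$ and $S$ are finite too. Since $g_j^{1/j}\to1/c$, the finiteness of $S$ forces $b_1\leq c$. The inequality is strict because $b_1$ increases and $c$ decreases with $t$. Now \eqref{eq:onecut} gives \eqref{eq:P}, and \eqref{eq:speed} gives the regularity.

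Conversely, take a solution and mark its attributes with a tilde. Expanding $\tilde V_i=\tilde P_i\sqrt{(z-\tilde a_i)(z-\tilde b_i)}$ at infinity gives the integral form of \eqref{eq:RS}, with $U'=z/\ell+\tilde G_*$. It shows that the midpoint of $\tilde I_i$ is positive, and that $\tilde I_i$ provides a solution of \eqref{eq:RS} for the weights $\tilde g_j=\int y^{-j}\tilde\mu_*(dy)$.

Let $0\leq g\leq\tilde g$, and let $\mu$ be the measure of Section \ref{sec:boltz} for $g$ and $m=tw_i$. By minimality, its pair $(R,S)$ is at most that of $\tilde I_i$. So $b\leq\tilde b_i$, and $P_m(x)\geq\tilde P_i(|x|)\geq0$ for $|x|<\tilde b_i$. By \eqref{eq:onecut}, the function
$$U(x)-2\int\log|x-x'|\,\mu(dx')$$
is constant on $[a,b]$ and no smaller on $[-\tilde b_i,\tilde b_i]$. (If $b=\tilde c$, let $m$ increase to $tw_i$.) For $g=\tilde g$, the measure $\tilde\mu_i$ satisfies the same equilibrium condition. The same statements hold on the dual side.

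The form $\langle\mu,\mu'\rangle=-\iint\log|x-x'|\,\mu(dx)\mu'(dx')$ is positive definite on compactly supported signed measures of mass zero and finite energy \cite[Lemma I.1.8]{ST}. Thus the equilibrium condition determines a measure of given mass, and $\mu=\tilde\mu_i$ when $g=\tilde g$. Hence $(\tilde g,\tilde g^*)$ is a finite solution of \eqref{eq:ring}. It dominates the combinatorial weights, and so $t\leq t_c$.

We may now take for $g$ and $g^*$ the combinatorial weights. Both triples of measures then satisfy the equilibrium conditions, on the same intervals, for the energy
$$\sum_iq_i\Big(\int\frac{x^2}{2\ell}\,d\mu_i+\langle\mu_i,\mu_i\rangle-\langle\mu_i,\mu_*\rangle\Big)+\int\frac{(y-1)^2}2\,d\mu_*+\langle\mu_*,\mu_*\rangle .$$
Its quadratic part is
\begin{equation}\label{eq:quad}
\sum_iq_i\big\|\mu_i-\tfrac12\mu_*\big\|^2+\big(1-\tfrac q4\big)\|\mu_*\|^2 .
\end{equation}
Since $q<4$, the energy is strictly convex when the masses are fixed, and the two triples coincide.
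\end{proof}

In particular, every solution has $I_0\subset I_1$ and $a_0-a_1\leq b_1-b_0$.

To perturb a solution we use a \emph{linear problem}. We are given intervals $I_0,I_1$ strictly to the left of $J$, and three real masses. We look for functions $G_0,G_1,G_*$, holomorphic off the respective intervals and equal to $\text{mass}/z+O(z^{-2})$ at infinity, such that
$$V_i=\frac{-2f_i(z)}{\sqrt{(z-a_i)(z-b_i)}},\qquad V_*=\frac{-2f_*(z)}{\sqrt{(z-c)(z-d)}},$$
where each $f$ is holomorphic near its interval. The problem is \emph{force-free} if the terms $z/\ell$ and $z-1$ are deleted from \eqref{eq:V}. We may also add to $V_*$ a \emph{source}, that is, a given function holomorphic near $J$.

If $e$ is one of the six endpoints, we write $f[e]$, $f'[e]$, $f''[e]$ for the value and the derivatives at $e$ of the corresponding function $f$. A solution with $b_1<c$ is the same as a solution of the linear problem with nonnegative densities and $f[e]=0$ for all $e$. In that case $f_i=\frac12P_i\,(z-a_i)(b_i-z)$ and $f_*=\frac12P_*\,(z-c)(d-z)$.

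\begin{lemm}\label{le:linear}
The linear problem has a unique solution, which is analytic in the endpoints and in the other data. Suppose that $f[e]=0$ at all six endpoints. Then
$$\partial_ef[e]=\tfrac12f'[e],\qquad\partial_{e'}f[e]=0\quad\text{for }e'\neq e.$$
If moreover $f'[e]=0$, then $\partial_ef'[e]=\frac34f''[e]$, and $\partial_{e'}f'[e]=0$ for $e'\neq e$.
\end{lemm}

\begin{proof}
If $m_i$ is the prescribed mass, Cauchy's formula on a contour around $I_i$ gives
$$f_i(z)=m_i-\frac1{4\pi\mathrm i}\oint\Big(\frac x\ell+G_*(x)\Big)\frac{\sqrt{(x-a_i)(x-b_i)}}{x-z}\,dx .$$
A similar formula expresses $f_*$ in terms of $G_0$ and $G_1$. This is a Fredholm equation, analytic in the data, so it suffices to prove uniqueness. A solution of the homogeneous problem comes from signed measures of mass zero whose potentials are constant on their intervals. Then \eqref{eq:quad} vanishes, and so do the measures.

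If $f[e]=0$, the derivatives $\partial_eG$ solve the homogeneous problem and therefore vanish. Hence $\partial_ef(z)=f(z)/(2(e-z))$ for the function $f$ attached to $e$, and $\partial_ef=0$ for the other two. The formulas follow.
\end{proof}

\begin{coro}\label{co:crit}
There is a solution at $t=t_c$, and it is critical.
\end{coro}

\begin{proof}
Let $t$ increase to $t_c$ to obtain a solution. If it were regular, we would have $f'[e]\neq0$ for all $e$. By Lemma \ref{le:linear} and the implicit function theorem, it would extend to some $t>t_c$, with positive densities. This contradicts Lemma \ref{le:unique}.
\end{proof}

\section{Potts model without external magnetic field: $h=0$}\label{sec:zero}

We first construct the solution at the critical point, which goes back to \cite{BBG}, and then we study its deformations. To any solution, with any $h\geq0$, we associate
$$V=\frac{V_1+(q-1)V_0}{\sqrt q},\qquad\Psi=V_*+e^{-\mathrm i\pi\theta}V .$$
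On both sides of $I_0$ we have $\Re V=0$ and $\Im V_*=-\cos\pi\theta\,\Im V$. On both sides of $J$ the same holds with $V$ and $V_*$ exchanged. Therefore
\begin{equation}\label{eq:bc}
\Psi\text{ is real on }I_0,\qquad e^{\mathrm i\pi\theta}\Psi\text{ is real on }J .
\end{equation}
One recovers $V$ and $V_*$ linearly from $\Psi(z)$ and $\overline{\Psi(\bar z)}=V_*+e^{\mathrm i\pi\theta}V$. At infinity,
\begin{equation}\label{eq:inf}
\Psi=\lambda\Big(z-z_c-\frac\kappa z+O(z^{-2})\Big),
\end{equation}
where, with $\bar w=(w_1+(q-1)w_0)/q=w+O(h^2)$,
$$\lambda=1+\frac{\sqrt q}\ell e^{-\mathrm i\pi\theta},\qquad z_c=\frac1\lambda,\qquad\lambda\kappa=-2\mathrm it\sin\pi\theta\,\big(\sqrt q\,\bar w-e^{-\mathrm i\pi\theta}\big).$$
Increasing real affine changes of $z$, and multiplication of $\Psi$ by positive constants, preserve the two quantities
$$X=\arg\lambda,\qquad Y=\frac\kappa{(\Im z_c)^2}.$$
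When $\Im z_c>0$, these are the only invariants of the expansion \eqref{eq:inf}. Note that $X$ is an increasing function of $\nu$ alone, $X+\arg Y$ is a strictly monotone function of $\bar w$ alone, and $Y$ is proportional to $t$.

For $\varphi\in(0,\pi)$, put $\omega=e^{\mathrm i\varphi}$ and
$$Z(\zeta)=\frac{-2\sin\varphi}{\zeta+\zeta^{-1}-2\cos\varphi}.$$
This function maps the upper half-plane conformally onto the complement of $[Z(1),Z(-1)]=[-\cot\frac\varphi2,\tan\frac\varphi2]$ in the Riemann sphere, and sends $\omega$ to infinity. The positive axis is sent to $[Z(1),0)$, the negative axis to $(0,Z(-1)]$, and the region $|\zeta|>1$ to the upper half-plane. Powers of $\zeta$ are taken with $\arg\zeta\in[0,\pi]$.

For real $\sT,\sB,\sC$, consider
\begin{equation}\label{eq:outer}
\zeta^{-\theta}\big((1+\sT\zeta)Z-\sB-\sC\zeta\big)
\end{equation}
as a function of $Z$. Near $\omega$ we have $\zeta^s=\omega^s\big(1+\mathrm is/Z-(s^2+\mathrm is\cot\varphi)/(2Z^2)+\cdots\big)$. So \eqref{eq:outer} has an expansion \eqref{eq:inf}, with $\lambda=\omega^{-\theta}(1+\sT\omega)$ and, to first order in $(\sT,\sB,\sC)$,
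\begin{equation}\label{eq:first}
\begin{gathered}
z_c=\mathrm i\theta-\mathrm i\sT\omega+\sB+\sC\omega,\\
\kappa=\tfrac12\theta(\theta-\mathrm i\cot\varphi)+\tfrac12\sT\omega(1-2\theta+\mathrm i\cot\varphi)-\mathrm i\theta\sB+\mathrm i(1-\theta)\sC\omega .
\end{gathered}
\end{equation}

\begin{lemm}\label{le:touch}
There are $t_\star,A_\star,K_\star>0$ and $z_\star\in\mathbb R$ such that the function $\Psi=A_\star\zeta^{-\theta}Z(\zeta)$, with $z=z_\star+K_\star Z(\zeta)$ and $\varphi=\varphi_\star$, is associated with a solution of parameters $(\nu_\star,0,t_\star)$. This solution has $b_0=b_1=c=z_\star$, and $t_\star=t_c(\nu_\star,0)$.
\end{lemm}

\begin{proof}
By \eqref{eq:first}, the invariants of $\zeta^{-\theta}Z$ are $X=-\theta\varphi$ and $Y=\frac12(1-\mathrm i\cot\varphi/\theta)$. The value of $X$ is that of the model when $\ell=\sqrt q\sin\theta(\pi-\varphi)/\sin\theta\varphi$. The value of $X+\arg Y$ is that of the model when $e^{-\mathrm i\theta\varphi}(\cot\varphi+\mathrm i\theta)$ is a positive multiple of $\sqrt q\,w-e^{-\mathrm i\pi\theta}$. Since
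$$\theta\sin\varphi\cos\theta\varphi-\cos\varphi\sin\theta\varphi=(1-\theta^2)\int_0^\varphi\sin s\,\sin\theta s\,ds,$$
these two conditions are exactly \eqref{eq:crit}. We choose $t_\star$ to match $|Y|$, and then $A_\star,K_\star,z_\star$ to match the three coefficients in \eqref{eq:inf}.

Define $V$ and $V_*$ from $\Psi$, and then $G_0=G_1$ and $G_*$ from \eqref{eq:V}, which is possible since $q\neq4$. The function $\Psi$ is bounded near the intervals and satisfies \eqref{eq:bc}. So $G_0$ has no jump across $J$, $G_*$ has none across $I_0$, and Cauchy's formula gives \eqref{eq:P}. Both densities are positive multiples of $|Z|(|\zeta|^\theta-|\zeta|^{-\theta})$ with $|\zeta|>1$, so we have a solution. It is critical, hence $t_\star=t_c(\nu_\star,0)$ by Lemma \ref{le:unique}.
\end{proof}

The next lemma converts the coefficients of \eqref{eq:outer} into parameters of the model.

\begin{lemm}\label{le:coord}
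There are constants $k,k'>0$ and a function $t_\reg$, analytic at $\nu_\star$ with $t_\reg(\nu_\star)=t_\star$, with the following property. Suppose that $\eps\to0$, $\varphi-\varphi_\star\to0$, and
$$h=O(\eps),\qquad\sT=O(\eps^{1-2\theta}),\qquad\sB=o(\eps),\qquad\sC=O(\eps^{2-2\theta}).$$
Suppose also that the invariants $(X,Y)$ of the parameters $(\nu,h,t)$ agree with those of \eqref{eq:outer} up to $O(\eps^2)$. Then
$$\nu-\nu_\star=k\sT+o(\eps^{1-2\theta}),\qquad\log\frac{t_\reg(\nu)}t=k'\sC+o(\eps^{2-2\theta}).$$
All these objects are continuous in $w$, and the estimates are locally uniform in $w$.
\end{lemm}

\begin{proof}
By \eqref{eq:first}, the partial derivatives of $(X,\theta^2Y)$ at $\sT=\sB=\sC=0$ are
\begin{align*}
\partial_\varphi&:\ \Big(-\theta,\ \frac{\mathrm i\theta}{2\sin^2\varphi}\Big),&
\partial_\sT&:\ \Big(\sin\varphi,\ \frac{\mathrm i}2\big((1-2\theta)\sin\varphi-\cos\varphi\cot\varphi\big)\Big),\\
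\partial_\sB&:\ (0,\ -\mathrm i\theta),&
\partial_\sC&:\ \big(0,\ -\sin\varphi+\mathrm i(2-\theta)\cos\varphi\big).
\end{align*}
The Jacobian of $(X,\theta^2\Im Y)$ with respect to $(\varphi,\sT)$ is $-\theta(1-\theta)\sin\varphi\neq0$. So near the critical point, the image of $\{\sB=\sC=0\}$ is an analytic graph $\Re Y=\mathfrak r(X,\Im Y)$. At the critical point, $\mathfrak r=\frac12$ and $\nabla\mathfrak r=0$.

Put $\Gamma=\Re Y-\mathfrak r(X,\Im Y)$. At the critical point, $t\,\partial_t\Gamma=\frac12$. We define $t_\reg(\nu)$ by the equation $\Gamma=0$, with $\bar w=w$. Then
$$\Gamma=\big(\tfrac12+o(1)\big)\log\frac t{t_\reg(\nu)}+O(\eps^2).$$

Next, $\partial_\varphi(X+\arg Y)=\theta(1-\theta^2)/(\theta^2+\cot^2\varphi)>0$. Since $\bar w=w+O(\eps^2)$, it follows that $\varphi-\varphi_\star=O(\eps^{1-2\theta})$. The derivatives above also show that $dX/d\sT=2\sin\varphi/(1+\theta)>0$ when $X+\arg Y$ is kept fixed. This gives the first estimate.

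Finally, $\Gamma$ vanishes when $\sB=\sC=0$. At the critical point, $\partial_\sB\Gamma=0$ and $\partial_\sC\Gamma=-\sin\varphi_\star/\theta^2$. Hence
$$\Gamma=-\Big(\frac{\sin\varphi_\star}{\theta^2}+o(1)\Big)\sC+O(\eps^{1-2\theta}|\sB|)+O(\eps^2),$$
which gives the second estimate.
\end{proof}

We set $F_\reg=-\log t_\reg$.

\section{Potts model with external magnetic field: $h\geq0$}\label{sec:field}

\subsection{Asymptotic behavior near the critical point}

The natural scale of a solution is the gap
$$\eps=c-b_0 .$$
We begin by describing the limits at this scale. Let $\mathcal P$ denote the Poisson integral in the upper half-plane. A \emph{profile} consists of a number $r\in[0,1]$ and three functions $\hat V_0,\hat V_1,\hat V_*$ with the following properties, where $r_0=1$ and $r_1=r$.

\begin{enumerate}
\item[(P1)] We have $\hat V_i(s)=\hat P_i(s)\sqrt{s+r_i}$ and $\hat V_*(s)=-\hat P_*(s)\sqrt{-s}$. The function $\hat P_i$ is holomorphic off $[0,\infty)$, the function $\hat P_*$ is holomorphic off $(-\infty,-r]$, and both are real on the rest of the real axis. Define $\rho_i=\frac1{2\pi}\Im\hat V_i(\cdot+\mathrm i0)$ on $(-\infty,-r_i]$ and $\rho_*=\frac1{2\pi}\Im\hat V_*(\cdot+\mathrm i0)$ on $[0,\infty)$, and extend them by zero. These densities are continuous, nonnegative and $O(|s|^{1-\theta})$ at infinity. In the upper half-plane,
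$$\Im\hat V_i=\pi\mathcal P[2\rho_i-\rho_*],\qquad\Im\hat V_*=\pi\mathcal P[2\rho_*-\rho_1-(q-1)\rho_0].$$
\item[(P2)] For some $H\geq0$, the function $\hat V_0-\hat V_1$ is $H$ times an average of the functions $(s+x)^{-1/2}$, $x\in[r,1]$. Moreover, $H=0$ if and only if $r=1$.
\item[(P3)] Define $\hat\Psi$ from $\hat V_0,\hat V_1,\hat V_*$ in the same way as $\Psi$. As $s\to\infty$,
$$\hat\Psi(s)=\begin{cases}(-s)^{-\theta}\big(s-B_0+O(s^{-1})\big)&\text{in the lower half-plane},\\(-1/s)^{-\theta}\big(-T+C_0/s+O(s^{-2})\big)&\text{in the upper half-plane},\end{cases}$$
where $B_0,T,C_0$ are real and the arguments of $-s$ and $-1/s$ lie in $[0,\pi]$.
\end{enumerate}
We put
$$C=C_0-\frac{\theta}{1-\theta}\,TB_0 .$$
If the expansions in (P3) are rewritten in terms of $s-B_0/(1-\theta)$, then $(B_0,T,C_0)$ is replaced by $(0,T,C)$. When $r>0$ we also put $D_i=\hat P_i(-r_i)$ and $D_*=\hat P_*(0)$. A profile is \emph{critical} if $r=0$, $D_1=0$ or $D_*=0$. The notion of profile depends only on $q$.

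\begin{lemm}\label{le:blow}
Consider a sequence of solutions with $\eps>0$, along which $w$ converges in $(0,\infty)$, and $h$, $\nu-\nu_\star$ and $t-t_\star$ tend to zero. Then $\eps\to0$, and along a subsequence there is a profile such that
\begin{gather*}
\nu-\nu_\star=k_1\eps^{1-2\theta}(T+o(1)),\qquad h=k_2\eps^{3/2-\theta}(H+o(1)),\\
\log\frac{t_\reg(\nu)}t=k_3\eps^{2-2\theta}(C+o(1)).
\end{gather*}
Moreover $(c-b_1)/\eps\to r$. If $r>0$, then $\eps^{\theta-1/2}P_i(b_i)\to k_4D_i$ and $\eps^{\theta-1/2}P_*(c)\to k_5D_*$. The constants $k_1,\dots,k_5$ are positive continuous functions of $w$.
\end{lemm}

\begin{proof}
Every subsequential limit of the solutions is a solution. By Lemma \ref{le:unique}, it is the one of Lemma \ref{le:touch}. Hence the endpoints converge and $\eps\to0$. In what follows $s=(z-c)/\eps$.

\smallskip
\emph{Step 1: bounds near the gap.} Put $x_0=c-2\eps$ and
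$$\kN=\eps^{1-\theta}+\sqrt\eps\,\big(P_0(x_0)+P_1(x_0)+P_*(c+2\eps)\big).$$
By \eqref{eq:P}, $P_i(x_0)-P_i(z)$ is the integral of $\frac{z-x_0}{(y-x_0)(y-z)}$ against a positive measure on $J$. At $z=b_i$ this integral is at most $P_i(x_0)$. Comparing the integrands, and arguing in the same way for $P_*$, we get, for $s$ in any bounded set,
\begin{equation}\label{eq:herg}
|P_i(z)|\lesssim\frac{\kN\sqrt\eps}{\operatorname{dist}(z,J)},\qquad|P_*(z)|\lesssim\frac{\kN\sqrt\eps}{\operatorname{dist}(z,I_1)},\qquad|\Psi(z)|\lesssim\frac\kN{|\Im s|}.
\end{equation}
Write $m_i=tw_i$. By \eqref{eq:speed},
\begin{equation}\label{eq:hbound}
h\asymp m_1-m_0\lesssim(b_1-b_0)P_0(b_0)\lesssim\sqrt\eps\,\kN .
\end{equation}

\smallskip
\emph{Step 2: a Laurent expansion.} Fix $\sigma\in\mathbb R$ and a constant $L$ large compared with $1+|\sigma|$. Let $\bar m=t\bar w$ and $\bar a=a(\bar m)$, where $a(\cdot)$ and $G_m$ refer to the face weights $g$ of the solution. Choose $K>0$ and $\varphi$ so that
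$$z=c+\sigma\eps+KZ(\zeta)$$
sends $\zeta=1$ to $\bar a$ and $\zeta=-1$ to $d$. Then $K-K_\star\to0$ and $\varphi-\varphi_\star\to0$. Put $\eta=\eps/(2K\sin\varphi)$. For bounded $s$,
\begin{equation}\label{eq:zetas}
\zeta\sim-\eta(s-\sigma)\ \text{ if }\Im s<0,\qquad\zeta\sim-\frac1{\eta(s-\sigma)}\ \text{ if }\Im s>0 .
\end{equation}
By \eqref{eq:bc}, the function $\mathcal G=\zeta^\theta\Psi$ extends by reflection to the annulus $\frac12L\eta<|\zeta|<2/(L\eta)$, minus a shrinking neighborhood of $1$. It is holomorphic there, except for simple poles at $\omega$ and $\bar\omega$.

On the circles $|\zeta|=(L\eta)^{\pm1}$ we have $|\mathcal G|\lesssim\kN\eps^{\pm\theta}$. Indeed, \eqref{eq:herg} gives this bound on a surrounding annulus, with an extra factor $|\zeta|/|\Im\zeta|$. To remove this factor, multiply $\mathcal G$ by a polynomial vanishing at the four real points of the boundary of that annulus, and apply the maximum principle.

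Now fix a small circle around $\zeta=1$. For $m\in[m_0,m_1]$, the endpoints $a(m)$ and $b(m)$ vary by at most $\eps$. Since $m_1-\bar m=(q-1)(\bar m-m_0)$, formula \eqref{eq:dG} gives
$$G_1+(q-1)G_0=qG_{\bar m}+O(h\eps)$$
on the upper half of this circle. If the left-hand side is replaced by $qG_{\bar m}$ in the definition of $\Psi$, then $\mathcal G$ extends holomorphically inside the circle. So the Cauchy integral $E$ of $\mathcal G$ over this circle is $O(h\eps)$ away from it, and $E(\infty)=0$. We obtain
\begin{equation}\label{eq:laurent}
\mathcal G=A\Big((1+\sT\zeta)Z-\sB-\sC\zeta+\sum_{j\geq1}\sB_j\zeta^{-j}+\sum_{j\geq2}\sC_j\zeta^j\Big)+E
\end{equation}
with real coefficients. The residue at $\omega$ gives $A(1+\sT\omega)=K\lambda\omega^\theta$, so $A-A_\star\to0$. Cauchy's estimates on the circles $|\zeta|=(L\eta)^{\pm1}$, together with \eqref{eq:hbound}, give
\begin{equation}\label{eq:coef}
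\begin{gathered}
|\sB|\lesssim\kN\eps^\theta,\qquad|\sB_j|\lesssim\kN\eps^\theta(L\eta)^j,\\
|\sT|\lesssim\kN\eps^{-\theta},\qquad|\sC|\lesssim\kN\eps^{1-\theta},\qquad|\sC_j|\lesssim\kN\eps^{-\theta}(L\eta)^j .
\end{gathered}
\end{equation}
Consequently, when $|s|$ is large and $|z-c|$ is small,
\begin{equation}\label{eq:growth}
|\Psi|\lesssim(\eps|s|)^{1-\theta}+\kN|s|^\theta .
\end{equation}

\smallskip
\emph{Step 3: the size of $\kN$.} By \eqref{eq:herg}, the functions $\sqrt\eps\,P_i/\kN$ and $\sqrt\eps\,P_*/\kN$ of the variable $s$ form normal families. Suppose that $\kN/\eps^{1-\theta}\to\infty$ along a subsequence. By \eqref{eq:growth}, the limits of these functions are $O(|s|^{\theta-1/2})$ along their respective half-lines. They are also nonnegative and nondecreasing in $|s|$ there. Since $\theta<\frac12$, they vanish identically, which contradicts the definition of $\kN$. Hence $\kN\asymp\eps^{1-\theta}$.

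\smallskip
\emph{Step 4: the limit.} Take $\sigma=0$ and divide $V_0,V_1,V_*$ by $2A\eta^{1-\theta}\sin\varphi$. Along a subsequence, these functions of $s$ converge, and so does $(c-b_1)/\eps$. The rescaled densities are $O((1+|s|)^{1-\theta})$ everywhere, by \eqref{eq:herg}, \eqref{eq:growth} and the boundedness of the original densities. So we may pass to the limit in $\Im V_i=\Im z/\ell+\pi\mathcal P[2\mu_i-\mu_*]$ and in the similar identity for $V_*$. The limiting densities are continuous at the endpoints because the functions $P$ are monotone. This gives (P1), as well as the statements about $D_i$ and $D_*$.

Inserting \eqref{eq:zetas} and \eqref{eq:coef} into \eqref{eq:laurent} gives (P3), with
\begin{equation}\label{eq:ident}
\sT=\eta^{1-2\theta}(T+o(1)),\qquad\sB=2\eta\sin\varphi\,(B_0+o(1)),\qquad\sC=2\eta^{2-2\theta}\sin\varphi\,(C_0+o(1)).
\end{equation}

By \eqref{eq:dG},
$$V_0-V_1=2\int_{m_0}^{m_1}\frac{dm}{\sqrt{(z-a(m))(z-b(m))}} .$$
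This gives the representation in (P2) and the estimate for $h$. If $r=1$, then $H=0$ by \eqref{eq:hbound}. If $r<1$ and $H=0$, then $\hat P_1$ vanishes on $(-1,-r)$, hence identically. All the densities then vanish by (P1), which contradicts (P3).

Finally, we repeat Step 2 with $\sigma=B_0/(1-\theta)$. Then \eqref{eq:ident} holds with $(0,C)$ in place of $(B_0,C_0)$. By \eqref{eq:hbound} and \eqref{eq:coef}, the two series and the term $E$ in \eqref{eq:laurent} are $O(\eps^2)$ near $\omega$. Lemma \ref{le:coord} now applies and gives the two remaining estimates.
\end{proof}

\begin{lemm}\label{le:prof}
\begin{enumerate}
\item[(i)] If a profile has $r=1$, there is $y\in[-1,1]$ such that
$$T=4^{2\theta-1}\,\frac{1-\theta}\theta\,y,\qquad C=4^{2\theta-2}\Big(1-\frac{1-\theta}\theta\,y^2\Big).$$
Moreover $D_0=D_1$ and $D_*$ are fixed positive multiples of $1-y$ and $1+y$, respectively. In particular, every critical profile has $(T,H)\neq(0,0)$.
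\item[(ii)] For each $\varrho\in\mathbb R$, at most countably many critical profiles satisfy $H>0$ and $T=\varrho H^{1/(\beta\delta)}$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Here $\hat V_0=\hat V_1$. Write $s=-\frac12-\frac14(\xi+\xi^{-1})$ with $\Im\xi>0$. The function $\xi^\theta\hat\Psi$ is real on the real axis. By (P3), it is bounded at $0$ and $O(|\xi|)$ at infinity. So it is affine, and
$$\hat\Psi=-4^{\theta-1}\xi^{-\theta}\Big(\xi+\frac{1-\theta}\theta\,y\Big)$$
for some real $y$. Expanding at $\xi=0$ and $\xi=\infty$ gives $T$ and $C$. The derivatives at $\xi=1$ and $\xi=-1$ give $D_0$ and $D_*$, and their nonnegativity gives $|y|\leq1$.

\smallskip
(ii) \emph{Profiles with a given $r\in[0,1)$.} Take a real linear combination of such profiles in which the coefficients sum to zero and the values of $T$ cancel. By (P2) and (P3), its densities are bounded. The function $\Im\hat V_i$ extends by even reflection to a bounded harmonic function on $\mathbb C\setminus[-r_i,\infty)$, with boundary values $-\pi\rho_*$. So $2\sup|\rho_i|\leq\sup|\rho_*|$. In the same way, $2\sup|\rho_*|\leq q\max_i\sup|\rho_i|$. Since $q<4$, the combination is zero.

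Thus, for a given $r$, a profile is determined by $T$, and $H$ is an affine function of $T$. As $0<1/(\beta\delta)<1$, at most two of these profiles satisfy $T=\varrho H^{1/(\beta\delta)}$. It remains to show that only countably many values $r\in(0,1)$ can occur.

\smallskip
\emph{Integral equations.} Let $r\in(0,1]$. The functions $\hat P$ are $O(|s|^{1/2-\theta})$, and their jumps are given by (P1). Cauchy's formula yields
\begin{equation}\label{eq:carl}
\begin{aligned}
\hat P_i(s)&=D_i-(s+r_i)\int_0^\infty\frac{\rho_*(y)\,dy}{(y-s)(y+r_i)^{3/2}},\\
\hat P_*(s)&=D_*+s\sum_iq_i\int_{r_i}^\infty\frac{\rho_i(-x)\,dx}{(x+s)\,x^{3/2}}.
\end{aligned}
\end{equation}
By (P2), $\hat P_0-\hat P_1\to0$ as $s\to-\infty$, that is,
\begin{equation}\label{eq:constr}
D_0-D_1=\int_0^\infty\rho_*(y)\big((y+r)^{-3/2}-(y+1)^{-3/2}\big)\,dy .
\end{equation}

Recall that $2\pi\rho_i(-x)=\hat P_i(-x)\sqrt{x-r_i}$ and $2\pi\rho_*(y)=\hat P_*(y)\sqrt y$. In terms of the functions $\rho_i(-x)x^{-3/2}$ and $\rho_*(y)y^{-3/2}$, each integral in \eqref{eq:carl} has a nonnegative kernel bounded by $\frac1{2\pi(x+y)}$. By Hilbert's inequality, such a kernel has norm at most $\frac12$ on $L^2(0,\infty)$. Eliminating $\rho_*$, we get a linear equation for the two square-integrable functions $\rho_i(-x)x^{-3/2}$, whose operator has norm at most $q/4<1$. Hence, for any $(D_0,D_1,D_*)$, the system \eqref{eq:carl} has a unique such solution, given by a Neumann series.

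This solution is analytic in $r$ on a neighborhood of $(0,1]$. Indeed, after the shift $x\mapsto x+r_i$, a small complex perturbation of $r$ multiplies the kernels by factors uniformly close to $1$. The densities are analytic, so we may deform the paths of integration in \eqref{eq:carl}. The functions $\hat V$ therefore continue across the real axis for large $|s|$, jointly analytically in $(s,r)$. It follows that the Laurent coefficients at infinity of $(-s)^\theta\hat\Psi$, $(-1/s)^\theta\hat\Psi$ and $\sqrt s\,(\hat V_0-\hat V_1)$ are analytic in $r$.

\smallskip
\emph{The two critical branches.} The right-hand side of \eqref{eq:constr} has the form $u_0D_0+u_1D_1+u_*D_*$. The functions $u_0,u_1,u_*$ are analytic in $r$, positive for $r<1$ and zero at $r=1$. So for a critical profile with $r\in(0,1)$, the vector $(D_0,D_1,D_*)$ is proportional to
$$(u_*,\,0,\,1-u_0)\qquad\text{or}\qquad(1+u_1,\,1-u_0,\,0).$$
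At $r=1$ these vectors are $(0,0,1)$ and $(1,1,0)$. The corresponding solutions of \eqref{eq:carl} are multiples of the explicit functions of (i) with $y=\pm1$, because the latter satisfy \eqref{eq:carl}.

Normalizing as in (P3), we obtain on each branch two functions $T(r)$ and $H(r)$. They are meromorphic near $(0,1]$ and regular at $1$, with $T(1)\neq0$ and $H(1)=0$. Suppose that $H>0$ and $T=\varrho H^{1/(\beta\delta)}$ for uncountably many $r$. Then this identity holds on an interval. So either $T$ vanishes identically, or $H'/H=\beta\delta\,T'/T$ identically. Both are impossible at $r=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:scaling}]
Let $w$ range over a compact interval. For $(\tau,h')\neq(0,0)$ with $h'\geq0$, define a size and a direction by
$$\Lambda(\tau,h')=|\tau|^{1/(1-2\theta)}+(h')^{1/(3/2-\theta)},\qquad\vartheta(\tau,h')=\operatorname{sgn}(\tau)\,\frac{|\tau|^{1/(1-2\theta)}}{\Lambda(\tau,h')}\in[-1,1].$$
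We evaluate them at $\tau=(\nu-\nu_\star)/k_1$ and $h'=h/k_2$, and we set
$$\Phi=\frac{F(\nu,h)-F_\reg(\nu)}{k_3\,\Lambda^{2-2\theta}} .$$
For small $\Lambda>0$, this is a continuous function of $(\Lambda,\vartheta,w)$.

By Lemma \ref{le:blow}, $\Lambda\lesssim\eps$ for all solutions with $\eps>0$ and with parameters near the critical point. This applies when $t<t_c$ is close to $t_c$, hence also in the limit $t=t_c$. So the critical solution has $\eps>0$ whenever $\Lambda>0$ is small.

Take a sequence with $\Lambda\to0$ and $\vartheta\to\vartheta_0$, and apply Lemma \ref{le:blow} at $t=t_c$. By Corollary \ref{co:crit}, the limiting profile is critical, so $(T,H)\neq(0,0)$. Along a subsequence we therefore have
\begin{equation}\label{eq:limit}
\frac\Lambda\eps\to\Lambda(T,H)>0,\qquad\vartheta(T,H)=\vartheta_0,\qquad\Phi\to\frac C{\Lambda(T,H)^{2-2\theta}} .
\end{equation}
Thus $\Phi$ is bounded for small $\Lambda$. Moreover, by Lemma \ref{le:prof}, the set of limit points of $\Phi$ as $\Lambda\to0$ and $\vartheta\to\vartheta_0$ is at most countable.

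This set is also the decreasing intersection, as $u\to0$, of the closures of the sets
$$\Phi\big(\{0<\Lambda<u,\ |\vartheta-\vartheta_0|<u\}\big),$$
in which $w$ is free to vary. These closures are compact intervals, so their intersection is a nonempty interval. Being countable, it is a single point $\mathfrak f(\vartheta_0)$.

It follows that $\mathfrak f$ is continuous and independent of $w$, and that $\Phi\to\mathfrak f(\vartheta)$ uniformly in $\vartheta$ as $\Lambda\to0$. Define $\mathfrak F=\Lambda^{2-2\theta}\,\mathfrak f(\vartheta)$ and $\mathfrak F(0,0)=0$. This function has the stated homogeneity, because
$$2-\alpha=\frac{2-2\theta}{1-2\theta},\qquad\beta\delta=\frac{3/2-\theta}{1-2\theta},\qquad1+\frac1\delta=\frac{2-2\theta}{3/2-\theta}.$$
Homogeneity also lets us absorb $k_3$ into $c_1$ and $c_2$, which gives the expansion of $F$.

Finally, $\mathfrak F(\tau,\cdot)$ is a pointwise limit of convex functions. So it is convex, and the derivatives converge wherever it is differentiable. Since $2-\alpha-\beta\delta=\beta$, this is the equation of state.
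\end{proof}

\subsection{Critical exponents}

The exponents $\alpha$ and $\delta$ come from the values of $\mathfrak f$ at $\pm1$ and at $0$.

\begin{proof}[Proof of Theorem \ref{th:exp} (a) and (c)]
For $h=0$, the profile in \eqref{eq:limit} has $r=1$ and $y=\pm1$. Then $C=-4^{2\theta-2}(1-2\theta)/\theta$, so $\mathfrak f(1)=\mathfrak f(-1)<0$. This proves (a).

For (c), we show that $\mathfrak f(0)>0$. Take $\nu=\nu_\star$, $h\to0^+$, and $t<t_c(\nu_\star,h)$ with $t\to t_\star$. By Jensen's inequality, $w_1^j+(q-1)w_0^j\geq qw^j$ for all $j$. So $t<t_\star$, and the face weights $g$ at $(\nu_\star,0,t)$ are at most those at $(\nu_\star,h,t)$.

Consider the zero-field solution at $(\nu_\star,0,t)$, with endpoints $a,b,c,d$ and gap $\eps$. Its limiting profile has $r=1$ and $y=0$, so
$$\log(t_\star/t)\asymp\eps^{2-2\theta},\qquad P_0(b)\lesssim\eps^{1/2-\theta}.$$
With the zero-field weights $g$, the series $R$ and $S$ still converge beyond $m=tw_1$, by the comparison above. This forces $b(tw_1)<c$. By \eqref{eq:speed},
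$$h\asymp tw_1-tw\lesssim\eps\,P_0(b)\lesssim\eps^{3/2-\theta}.$$
Hence $\log(t_\star/t)\gtrsim h^{1+1/\delta}$. Taking $t$ close to $t_c(\nu_\star,h)$ gives $\mathfrak f(0)>0$. So $F(\nu_\star,h)-F(\nu_\star,0)$ is equivalent to a positive constant times $h^{1+1/\delta}$. By convexity this equivalent can be differentiated, which proves (c).
\end{proof}

For $\beta$ and $\gamma$, the limit $h\to0$ is taken first, and we need exact formulas. Fix $\nu\neq\nu_\star$ close to $\nu_\star$, and consider the solution at $h=0$ and $t=t_c$. Write $I_0=I_1=[a,b]$ and $P=P_0=P_1$. By \eqref{eq:limit} and Lemma \ref{le:prof} (i),
\begin{equation}\label{eq:types}
\begin{gathered}
\eps\sim\mathrm{const}\cdot|\nu-\nu_\star|^{1/(1-2\theta)},\\
P(b)=0<P_*(c)\ \text{ if }\nu>\nu_\star,\qquad
P_*(c)=0\ \text{ and }\ P(b)\sim\mathrm{const}\cdot\eps^{1/2-\theta}\ \text{ if }\nu<\nu_\star .
\end{gathered}
\end{equation}
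Here and below, $\mathrm{const}$ denotes a positive constant depending only on $q$ and $w$.

We use several force-free problems on these intervals. Let $\dot f$ and $\dot f_*$ correspond to the masses $(w,w,1)$. For zero masses, let $K_\infty$, $K_a$ and $K_b$ be the values of $f_*(c)$ produced by the sources
$$\frac q{\sqrt{(z-a)(z-b)}}\qquad\text{and}\qquad\frac q{(z-e)\sqrt{(z-a)(z-b)}},\quad e\in\{a,b\}.$$

\begin{lemm}\label{le:images}
As $\nu\to\nu_\star$, each of $\dot f(b)$, $\dot f_*(c)$ and $K_\infty$ is equivalent to $\mathrm{const}\cdot\eps^{\theta-1/2}$. Moreover, $K_a=O(\eps^{\theta-1/2})$ and $K_b\sim\mathrm{const}\cdot\eps^{-1}$.
\end{lemm}

\begin{proof}
In all these problems $G_0=G_1$. Adding the source divided by $q$ to $G_0$ and $G_1$ removes the source. Thus $K_\infty$ corresponds to the masses $(1,1,0)$, and $K_e$ corresponds to zero masses and to a function $f$ having a simple pole of residue $1$ at $e$.

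We use an elliptic parametrization, as in \cite{BBG}. By the implicit function theorem, there are $z_0$, $K$, $\varphi$ and a small $p>0$ such that
$$z(\zeta)=z_0+K\sum_{j\in\mathbb Z}Z(p^j\zeta)$$
sends $1,\sqrt p,-\sqrt p,-1$ to $a,b,c,d$. Here $K\to K_\star$, $\varphi\to\varphi_\star$ and $\eps\sim8K\sqrt p\,\sin\varphi$. This function is elliptic of order two on $\mathbb C^*/p^{\mathbb Z}$, invariant under $\zeta\mapsto1/\zeta$, and real on the real axis. It therefore identifies the upper half-plane modulo $p^{\mathbb Z}$ with the complement of the two intervals.

In the local coordinates $v=\log(\pm\zeta/\sqrt p)$ we have $z-b\sim-\eps_bv^2$ and $z-c\sim\eps_cv^2$, where $\eps_b\sim\eps_c\sim\eps/4$. Put $\Omega=\Psi\,\zeta z'(\zeta)$. Then $\Omega(p\zeta)=\Omega(\zeta)$, and $\zeta^\theta\Omega$ is real on the real axis. Expanding at the endpoints, where $f$ is regular, we get
\begin{equation}\label{eq:edge}
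\Omega(\sqrt p)=4\sqrt q\,\sin\pi\theta\,\sqrt{\frac{\eps_b}{b-a}}\,f(b),\qquad
e^{\mathrm i\pi\theta}\Omega(-\sqrt p)=4\sin\pi\theta\,\sqrt{\frac{\eps_c}{d-c}}\,f_*(c).
\end{equation}
Such a function $\Omega$ is determined by its polar parts. Indeed, a holomorphic function on $\mathbb C^*$ with $\mathcal G(p\zeta)=p^\theta\mathcal G(\zeta)$ has no nonzero Laurent coefficient.

For the masses $(m,m,m_*)$, the only pole in the closed upper half-plane modulo $p^{\mathbb Z}$ is $\omega$. Matching the residue with \eqref{eq:inf} gives
\begin{gather*}
\Omega=\sum_j(p^j\zeta)^{-\theta}(A'+T'p^j\zeta)\,Z(p^j\zeta),\\
A'+T'\omega=-2\sin\pi\theta\ \omega^\theta\big(\sqrt q\,m-e^{-\mathrm i\pi\theta}m_*\big),
\end{gather*}
with $A'$ and $T'$ real. On $|\zeta|=\sqrt p$ the term $j=-1$ dominates, and
$$\Omega\sim4\sin\pi\theta\,\big(\sqrt q\,m\sin\theta\varphi+m_*\sin\theta(\pi-\varphi)\big)(\zeta/p)^{-\theta}.$$
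With \eqref{eq:edge}, this gives the first three estimates.

For $K_b$, the only pole is at $\sqrt p$. The part of $\Psi$ that is singular there is odd in $v$, so $\Omega$ has no term in $1/v$. The function
$$\varpi(u)=\frac{u^{1-\theta}(\theta u+1-\theta)}{(u-1)^2}$$
equals $(\log u)^{-2}+O(1)$ near $u=1$. Hence
$$\Omega=-\frac{4\sqrt q\,\sin\pi\theta}{\sqrt{\eps_b(b-a)}}\sum_j\varpi\big(p^{j-1/2}\zeta\big).$$
At $\zeta=-\sqrt p$, the term $j=0$ dominates, and $e^{\mathrm i\pi\theta}\varpi(-1)=-(1-2\theta)/4$. So \eqref{eq:edge} gives $K_b\sim\mathrm{const}\cdot\eps^{-1}$.

For $K_a$, the function $\Omega$ is a bounded multiple of $\sum_j\varpi(p^j\zeta)$, which is $O(p^{\theta/2})$ at $-\sqrt p$. This gives the last estimate.
\end{proof}

\begin{lemm}\label{le:resp}
Let $\nu$ be close to $\nu_\star$, and write $t=t_c(\nu,0)$. If $\nu>\nu_\star$, then $M_0(\nu)=w/\dot f(b)$. If $\nu<\nu_\star$, then $M_0(\nu)=0$ and
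$$\chi(\nu)=\frac w{(q-1)\dot f_*(c)}\Big(K_\infty-tw\,\frac{K_a}{f'[a]}-tw\,\frac{K_b}{f'[b]}\Big).$$
\end{lemm}

\begin{proof}
The derivatives of the linear problem with respect to $t$ and $h$ are force-free problems. At $h=0$, the $h$-derivative has masses $(-\frac{tw}{q-1},tw,0)$. It is solved by multiples of the arcsine law, with $f_0=-\frac{tw}{q-1}$, $f_1=tw$ and $f_*=0$. The $t$-derivative is given by $\dot f$ and $\dot f_*$, and Lemma \ref{le:images} shows that $\dot f(b)$ and $\dot f_*(c)$ are positive.

\smallskip
\emph{The case $\nu>\nu_\star$.} Here $f'[b]=0$ and $f''[b]=-P'(b)(b-a)>0$. Impose $b_0=b_1-u$, and consider the six equations $f[e]=0$ together with $f'[b_1]=0$, in the unknowns $a_0,a_1,b_1,c,d,t,h$. By Lemma \ref{le:linear}, the Jacobian at $u=0$ is block triangular. One block is diagonal with nonzero entries. The other is that of $(f[b_0],f[b_1])$ with respect to $(t,h)$, namely
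$$\begin{pmatrix}\dot f(b)&-tw/(q-1)\\\dot f(b)&tw\end{pmatrix}.$$
It is invertible, so the unknowns are analytic functions of $u$. They vary by $O(u^2)$, since the $u$-derivatives of all seven equations vanish at $u=0$.

Consequently $f'[b_0]=-\frac34f''[b]\,u+O(u^2)$, and $P_0(b_0)>0$ for small $u>0$. The measure $\mu_*$ stays positive by continuity. So $P_0$ and $P_1$ are decreasing, and all the densities are nonnegative. Differentiating $f[b_1]=0$ and $f[b_0]=0$ with respect to $u$ gives
$$\partial_tf[b_1]\,\frac{dt}{du}+\partial_hf[b_1]\,\frac{dh}{du}=0,\qquad\frac{q\,tw}{q-1}\,\frac{dh}{du}=\frac38f''[b]\,u+O(u^2).$$
So all small $h>0$ are reached. These solutions are critical, hence $t=t_c(\nu,h)$ by Lemma \ref{le:unique}. The first identity then gives $M_0=w/\dot f(b)$.

\smallskip
\emph{The case $\nu<\nu_\star$.} We now solve the six equations $f[e]=0$ together with $f'[c]=0$, for the six endpoints and $t$, as functions of $h$. The Jacobian is invertible because $f''[c]\neq0$ and $\dot f_*(c)\neq0$. As before, the densities are nonnegative and $t(h)=t_c(\nu,h)$ for small $h\geq0$. By Lemma \ref{le:linear}, along this family,
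\begin{equation}\label{eq:along}
\partial_tf[c]\,t'(h)+\partial_hf[c]=0 .
\end{equation}
In particular $t'(0)=0$, so $M_0=0$.

To compute $\partial_hf[c]$ for $h\neq0$, we subtract the multiples of the arcsine laws that carry the masses. What remains is the force-free problem with zero masses and source
$$\Sigma(z)=\frac{tw_1}{\sqrt{(z-a_1)(z-b_1)}}-\frac{tw_0}{\sqrt{(z-a_0)(z-b_0)}},$$
which vanishes at $h=0$. For $e\in\{a,b\}$, differentiating $f[e_i]=0$ at $h=0$ gives
$$\frac{de_1}{dh}=-\frac{2tw}{f'[e]},\qquad\frac{de_0}{dh}=\frac{2tw}{(q-1)f'[e]} .$$
Therefore
$$\frac{d\Sigma}{dh}\Big|_{h=0}=\frac{tw}{q-1}\cdot\frac q{\sqrt{(z-a)(z-b)}}\Big(1-\sum_{e\in\{a,b\}}\frac{tw}{f'[e]\,(z-e)}\Big).$$
Differentiating \eqref{eq:along} at $h=0$ gives the formula for $\chi=-t''(0)/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exp} (b) and (d)]
For $\nu<\nu_\star$ close to $\nu_\star$, Lemma \ref{le:resp} gives $M_0=0$. For $\nu\to\nu_\star^+$, Lemmas \ref{le:images} and \ref{le:resp} give $M_0\sim\mathrm{const}\cdot\eps^{1/2-\theta}$. By \eqref{eq:types}, this is (b).

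For $\nu\to\nu_\star^-$, the quantity $f'[a]=\frac12P(a)(b-a)$ has a positive limit, while $-f'[b]=\frac12P(b)(b-a)\sim\mathrm{const}\cdot\eps^{1/2-\theta}$. So the term containing $K_b$ dominates in Lemma \ref{le:resp}, and
$$\chi(\nu)\sim\mathrm{const}\cdot\frac{\eps^{-1}}{\eps^{\theta-1/2}\,\eps^{1/2-\theta}}=\mathrm{const}\cdot\eps^{-1}.$$
By \eqref{eq:types}, this is (d).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} C.~F. Baillie and D.~A. Johnston, A numerical test of KPZ scaling: Potts models coupled to two-dimensional quantum gravity, arXiv:hep-lat/9204002.

\bibitem{BBM1} O. Bernardi and M. Bousquet-M\'elou, Counting colored planar maps: algebraicity results, \emph{J. Combin. Theory Ser. B} 101 (2011), 315--377.

\bibitem{BBM2} O. Bernardi and M. Bousquet-M\'elou, Counting coloured planar maps: differential equations, \emph{Comm. Math. Phys.} 354 (2017), 31--84.

\bibitem{BBG2} G. Borot, J. Bouttier and E. Guitter, More on the $O(n)$ model on random maps via nested loops: loops with bending energy, \emph{J. Phys. A} 45 (2012), 275206.

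\bibitem{BBG} G. Borot, J. Bouttier and E. Guitter, Loop models on random maps via nested loops: case of domain symmetry breaking and application to the Potts model, \emph{J. Phys. A} 45 (2012), 494017.

\bibitem{BK} D.~V. Boulatov and V.~A. Kazakov, The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents, \emph{Phys. Lett. B} 186 (1987), 379--384.

\bibitem{BMN} M. Bousquet-M\'elou and H. Notarantonio, The 3-state Potts model on planar triangulations: explicit algebraic solution, arXiv:2510.08414.

\bibitem{BDG} J. Bouttier, P. Di Francesco and E. Guitter, Planar maps as labeled mobiles, \emph{Electron. J. Combin.} 11 (2004), R69.

\bibitem{BG} J. Bouttier and E. Guitter, Planar maps and continued fractions, \emph{Comm. Math. Phys.} 309 (2012), 623--662.

\bibitem{Daul} J.-M. Daul, $Q$-states Potts model on a random planar lattice, arXiv:hep-th/9502014.

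\bibitem{EB} B. Eynard and G. Bonnet, The Potts-$q$ random matrix model: loop equations, critical exponents, and rational case, \emph{Phys. Lett. B} 463 (1999), 273--279.

\bibitem{GJSZ} A. Guionnet, V.~F.~R. Jones, D. Shlyakhtenko and P. Zinn-Justin, Loop models, random matrices and planar algebras, \emph{Comm. Math. Phys.} 316 (2012), 45--97.

\bibitem{Kazakov} V.~A. Kazakov, Exactly solvable Potts models, bond- and tree-like percolation on dynamical (random) planar lattice, \emph{Nucl. Phys. B Proc. Suppl.} 4 (1988), 93--97.

\bibitem{KPZ} V.~G. Knizhnik, A.~M. Polyakov and A.~B. Zamolodchikov, Fractal structure of 2D quantum gravity, \emph{Mod. Phys. Lett. A} 3 (1988), 819--826.

\bibitem{OpenAI} OpenAI, Metric-measure limits of subcritical FK and spanning-tree planar maps, preprint (2026), github.com/openai/math.

\bibitem{Pei} Y.~R. Pei, Mixing-rate and thermal exponents for planar random-cluster models, arXiv:2612.12312.

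\bibitem{ST} E.~B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Sheffield} S. Sheffield, Quantum gravity and inventory accumulation, \emph{Ann. Probab.} 44 (2016), 3804--3848.

\bibitem{Tokka} N. Tokka, Ising model with external magnetic field on random planar maps: Critical exponents, arXiv:2511.03688.

\bibitem{Widom} B. Widom, Equation of state in the neighborhood of the critical point, \emph{J. Chem. Phys.} 43 (1965), 3898--3905.

\bibitem{ZJ} P. Zinn-Justin, The dilute Potts model on random surfaces, \emph{J. Stat. Phys.} 98 (2000), 245--264.

\end{thebibliography}

\end{document}
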